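\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\titleformat{\section}{\normalfont\large\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\normalsize\bfseries}{\thesubsection}{1em}{}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
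\newcommand{\cX}{\mathcal{X}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Qlb}{\overline{\bQ}_\ell}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Stability conditions on the K\"ahler moduli of hyperk\"ahler varieties}
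\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mirror symmetry predicts that a general point of the K\"ahler modular variety of a hyperk\"ahler variety defines a Bridgeland stability condition, however far it lies from the large volume limit. We prove this for generalized Kummer varieties of abelian surfaces and for varieties of $\mathrm{K3}^{[n]}$-type, in every dimension and every Picard number, apart from an explicit countable class of varieties defined over number fields. The omitted K\"ahler parameters lie in finitely many proper weakly special subvarieties. Consequently, the periods of a Zariski general member of a mirror family are central charges. The proof combines reduction modulo $p$, jumps of Picard numbers, and unipotent dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}

A Calabi--Yau variety is expected to carry a Bridgeland stability condition for each point of the complex moduli space of its mirror. These stability conditions should make up its stringy K\"ahler moduli space. Classical K\"ahler geometry describes only a neighborhood of a cusp of this space, so a basic difficulty is to construct stability conditions over the rest of it.

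For K3 and abelian surfaces, this was achieved by Bridgeland \cite{Bri08}. His theorem underlies the identification of stringy K\"ahler moduli with lattice-polarized complex moduli, carried out by Bayer and Bridgeland \cite[Section~7]{BB17} for K3 surfaces and by Fan and Lai \cite{FL26} for abelian surfaces. In higher dimensions, Li \cite{Li26} recently showed that every smooth complex projective variety has stability conditions. They exist over any field \cite{LLL26} and satisfy the full support property \cite{Che26}; see also \cite{GRRZ26}, and \cite{LMPSZ25} for earlier results on Hilbert schemes of certain surfaces. The general construction works near the large volume limit. Bridgeland leaves that region by means of Mukai's inequality $v^2\geq-2$ for stable objects, whose proof is specific to dimension two.

In this paper, we leave the large volume region for the higher-dimensional relatives of K3 and abelian surfaces. Let $X$ be a \emph{hyperk\"ahler variety}, that is, a complex projective irreducible holomorphic symplectic manifold, of dimension $2n\geq4$. Let $q$ be its Beauville--Bogomolov--Fujiki form, and let $\mathrm{Pos}(X)\subseteq\NS(X)_\bR$ be the component of $\{q>0\}$ containing the ample cone. Each point of
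$$
\cK(X)=\{\omega\in\NS(X)_\bC\mid\mathrm{Im}(\omega)\in\mathrm{Pos}(X)\}
$$
gives a candidate central charge
$$
Z_\omega(E)=-\int_Xe^{-\omega}v(E),\qquad v(E)=\ch(E)\sqrt{\td_X}.
$$
Throughout, stability conditions are numerical and satisfy the support property with respect to the whole numerical Grothendieck group.

\begin{defn}
A class $\omega\in\cK(X)$ is \emph{realized} if $Z_\omega$ is the central charge of a stability condition on $\Db(X)$.
\end{defn}

Consider the lattice $N(X)=\bZ\alpha\oplus\NS(X)\oplus\bZ\beta$, where $\alpha,\beta$ are isotropic, orthogonal to $\NS(X)$, and satisfy $(\alpha,\beta)=-1$. The map $\omega\mapsto[\alpha+\omega+\frac12q(\omega)\beta]$ identifies $\cK(X)$ with a component of the period domain of $N(X)$. We call
$$
\cM(X)=\mathrm{O}^+(N(X))\backslash\cK(X)
$$
the \emph{K\"ahler modular variety} of $X$. It is quasi-projective, and its dimension is the Picard number $\rho(X)$.

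Our method has one arithmetic limitation. Let $T(X)=\NS(X)^\perp$ be the transcendental lattice. The Hodge endomorphisms of $T(X)_\bQ$ form a field $\mathsf{E}(X)$, which is totally real or CM.

\begin{defn}
We say that $X$ is \emph{odd arithmetic} if it can be defined over a number field, $\mathsf{E}(X)$ is totally real, and $T(X)_\bQ$ has odd dimension over $\mathsf{E}(X)$.
\end{defn}

There are only countably many such varieties up to isomorphism.

\begin{thm}\label{thm:main}
Let $X$ be the generalized Kummer variety of an abelian surface, or a hyperk\"ahler variety of $\mathrm{K3}^{[n]}$-type. Assume that $X$ is not odd arithmetic. Then there is a finite union $\Delta\subseteq\cM(X)$ of proper weakly special subvarieties such that every $\omega\in\cK(X)$ whose image lies outside $\Delta$ is realized.
\end{thm}

Weakly special subvarieties are closed algebraic subvarieties (see Section~\ref{subsec:weakly-special}). Thus stability conditions exist over a dense Zariski open subset of $\cM(X)$. The class $\mathrm{Im}(\omega)$ need not be ample, and its volume can be arbitrarily small. The theorem applies, for instance, to all generalized Kummer varieties of an abelian surface that has even Picard number or cannot be defined over a number field.

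The deformation type of $X$ is used only to verify the hypothesis of the following general result.

\begin{thm}\label{thm:general}
Let $X$ be a hyperk\"ahler variety with $b_2(X)\geq6$ that is not odd arithmetic. Suppose that some autoequivalence of $\Db(X)$ takes a skyscraper sheaf to an object of nonzero rank. Then the conclusion of Theorem~\ref{thm:main} holds for $X$.
\end{thm}

As for surfaces, we call a hyperk\"ahler variety $Y$ a \emph{mirror partner} of $X$ if $T(Y)\cong N(X)$; compare \cite{Cam16,FL26}. A suitably oriented isometry turns the periods of $\NS(Y)$-polarized deformations of $Y$ into points of $\cK(X)$.

\begin{cor}\label{cor:mirror}
Let $X$ be as in Theorem~\ref{thm:main} or~\ref{thm:general}, and let $Y$ be a mirror partner of $X$. Consider a locally complete algebraic family of $\NS(Y)$-polarized deformations of $Y$ over a smooth connected quasi-projective variety $B$. Then, over a dense Zariski open subset of $B$, all values of the multivalued period map are realized on $X$.
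\end{cor}

These are existence statements. Let $\Stab_{\rm red}(X)$ be the space of stability conditions whose central charge is a multiple of some $Z_\omega$. By Bridgeland's deformation theorem, the map $\Stab_{\rm red}(X)/\bC\to\cK(X)$ is a local isomorphism, and our theorems concern its image. We do not prove that it is a covering map, and we do not compute $\Delta$.

\begin{ques}
Is the component of $\Stab_{\rm red}(X)/\bC$ containing the large volume limit a covering space of the complement of a locally finite hyperplane arrangement, as it is for K3 surfaces?
\end{ques}

Here is the idea of the proof. We specialize $X$ to a variety $X_0$ over $\overline{\bF}_p$ with a nonzero class $\tau\in\NS(X_0)_\bC$ whose positive powers pair trivially with all cycles coming from $X$. The central charges $Z_{\omega+t\tau}$ on $X_0$ then all restrict to $Z_\omega$ on $X$. Stability conditions lift from $X_0$ to $X$, so it is enough to realize $\omega+t\tau$ on $X_0$ for one value of $t$. These points form a totally geodesic disc in a period domain attached to $X_0$. By Ratner's theory, such a disc can usually be moved by an autoequivalence so that it meets the large volume region.

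Jumps of Picard numbers modulo $p$ were used to construct rational curves on K3 surfaces in \cite{BHT11,LL12}. Unipotent dynamics was brought into hyperk\"ahler geometry by Verbitsky \cite{Ver15} and by Amerik and Verbitsky \cite{AV17}. Our argument draws on both ideas.

\bigskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:stability} treats the lifting of stability conditions and the large volume region, for arbitrary smooth projective varieties. In Section~\ref{sec:reduction}, we construct $X_0$, the class $\tau$, and an arithmetic group of symmetries. Section~\ref{sec:discs} contains the dynamical argument and the proofs of Theorems~\ref{thm:main} and~\ref{thm:general} and Corollary~\ref{cor:mirror}.

\section{Stability conditions and specialization}
\label{sec:stability}

This section provides the two sources of stability conditions that we need. Neither involves hyperk\"ahler geometry. All functors are derived.

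\subsection{Lifting from a special fiber}

Let $X$ be a smooth complex projective variety. A \emph{specialization} of $X$ consists of
\begin{itemize}
\item a complete discrete valuation ring $R$ with algebraically closed residue field $k$ and fraction field $K$, together with a field isomorphism $\overline K\cong\bC$, and
\item a smooth projective $R$-scheme $\cX$ together with an isomorphism $\cX_{\overline K}\cong X$.
\end{itemize}
We write $X_0=\cX_k$. The specialization maps $\spe$ on Grothendieck groups and Chow rings are compatible with products, Chern characters and degrees.

The next proposition is a version of Langton's argument \cite{Lan75}, which was adapted to Bridgeland stability in \cite{BLM21}. We claim no priority for the principle that stability conditions deform. Results of this kind have been announced by Li, Macr\`i, Perry, Stellari and Zhao, and related comparison theorems appear in \cite{DBC26}. We give a proof because we need mixed characteristic, and central charges defined by classes that do not extend to $\cX$.

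\begin{prop}\label{prop:lift}
Let $(Z,\sP_0)$ be a stability condition on $\Db(X_0)$ such that $Z\circ\spe$ factors through numerical equivalence on $X$. Then $Z\circ\spe$ is the central charge of a stability condition on $\Db(X)$.
\end{prop}

\begin{proof}
The integral closure $R'$ of $R$ in a finite extension of $K$ is a complete discrete valuation ring with residue field $k$. Let $\nu\colon X_0\to\cX_{R'}$ be the inclusion. A \emph{model} of $E\in\Db(X)$ is an object $\cE\in\Db(\cX_{R'})$, for some $R'$, with $\cE_{\overline K}\cong E$. Every object has a model, and enlarging $R'$ does not change $\nu^*\cE$. If $E\neq0$, then $\nu^*\cE\neq0$ by properness and Nakayama's lemma. Set
$$
\sP(\phi)=\{E\in\Db(X)\mid\nu^*\cE\in\sP_0(\phi)\text{ for some model }\cE\text{ of }E\}.
$$
These additive subcategories are compatible with shifts and with $Z\circ\spe$. Semicontinuity gives $\Hom(\sP(\phi),\sP(\phi'))=0$ for $\phi>\phi'$. For $A\in\Db(X)$ and $E\in\sP(\phi)$, the support property on $X_0$ gives
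$$
|\chi(A,E)|=|\chi(\spe A,\spe E)|\leq C_A\,|Z(\spe E)|,
$$
with $C_A$ depending only on $A$. This is the support property on $X$.

It remains to show that a nonzero object $E$ with a model $\cE$ has a Harder--Narasimhan filtration, with phases at most $\phi^+(\nu^*\cE)$. We may assume $R'=R$. Recall that the mass of an object of $\Db(X_0)$ is the sum of the values of $|Z|$ on its Harder--Narasimhan factors. It is subadditive in exact triangles \cite{Ike21}. By the support property, there are finitely many classes of semistable objects with mass below any given bound. We may therefore use induction on $\mass(\nu^*\cE)$.

\medskip
\noindent\textbf{Elementary modifications.}
Put $\cE_0=\cE$. Given a model $\cE_m$ of $E$, let
$$
F_m\longrightarrow\nu^*\cE_m\longrightarrow G_m
$$
be the triangle in which $F_m$ is the first Harder--Narasimhan factor, of phase $\phi_m$. Let $\cE_{m+1}$ be the fiber of the adjoint map $\cE_m\to\nu_*G_m$. It is again a model of $E$. The counit $\nu^*\nu_*G_m\to G_m$ has fiber $G_m[1]$. The octahedral axiom thus gives a triangle
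\begin{equation}\label{eq:langton}
G_m\longrightarrow\nu^*\cE_{m+1}\longrightarrow F_m
\end{equation}
such that $\nu^*\cE_{m+1}\to\nu^*\cE_m$ is the composition through $F_m$.

By \eqref{eq:langton}, neither $\mass(\nu^*\cE_m)$ nor $\phi_m$ increases with $m$, and $\phi^-(\nu^*\cE_m)$ does not decrease. Hence the pairs $(\phi_m,|Z(F_m)|)$ take finitely many values. If $\phi_{m+1}=\phi_m$, then the composition $F_{m+1}\to F_m$ is a monomorphism in $\sP_0(\phi_m)$, because $\Hom(\sP_0(\phi_m),G_m)=0$. So the pairs are lexicographically non-increasing, and therefore eventually constant. After discarding finitely many terms, all $\phi_m$ are equal and all maps $F_{m+1}\to F_m$ are isomorphisms.

\medskip
\noindent\textbf{Passage to the limit.}
Let $\cF$ be the homotopy limit of the $\cE_m$ in $\mathrm{D_{qc}}(\cX)$. Fix an embedding $\cX\subseteq\bP^N_R$. The cohomological functors $\cG\mapsto H^l(X_0,\nu^*\cG(j))$ commute with products. The Milnor sequence gives
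$$
H^l(\nu^*\cF(j))=\varprojlim H^l(\nu^*\cE_m(j))=\varprojlim H^l(F_m(j))=H^l(F_0(j))
$$
for all $l$ and $j$. Hence the composition $\nu^*\cF\to\nu^*\cE_1\to F_0$ is an isomorphism.

The complex $R\Gamma(\cF(j))$ is a homotopy limit of perfect complexes over the complete ring $R$, so it is derived complete. Its reduction to $k$ is perfect, so it is perfect itself. By Beilinson's decomposition for $\bP^N_R$, the object $\cF$ lies in $\Db(\cX)$.

Thus $\cF_{\overline K}\in\sP(\phi_0)$. The cone $\cG$ of $\cF\to\cE_0$ satisfies $\nu^*\cG\cong G_0$, which has smaller mass than $\nu^*\cE$ and has phases less than $\phi_0$. Either $\cG_{\overline K}=0$ or the induction hypothesis applies to it. In both cases we obtain the filtration of $E$.
\end{proof}

\subsection{The large volume region}

Let $Y\subseteq\bP^N$ be a smooth projective variety of dimension $d$ over an algebraically closed field of any characteristic. Let $h$ be the hyperplane class and $\cN$ the normal bundle. We use the following consequence of \cite{Li26}, \cite[Sections~5 and~6]{LLL26} and \cite[Corollary~B and Section~4]{Che26}.

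\begin{thm}\label{thm:Li}
For $a\gg0$, there is a stability condition $\sigma_a=(W_a,\sP_a)$ on $\Db(Y)$ with
$$
W_a(E)=-\int_Ye^{-iah}\ch(E)\td(\cN)^{-1}.
$$
For each $j\in\bZ$ and $\varepsilon>0$, if $a$ is large enough, then every nonzero $E\in\sP_a(\phi)$ satisfies
$$
E(j)\in\sP_a([\phi-\varepsilon,\phi+\varepsilon])
\qquad\text{and}\qquad
|W_a(E(j))-W_a(E)|\leq\varepsilon|W_a(E)|.
$$
\end{thm}

Here $E$ is semistable exactly when its pushforward $E'$ to $\bP^N$ is, so both estimates are inherited from $\bP^N$. The second follows from the bounds $a^{N-m}|\ch_m(E')|\leq C|W_a(E)|$ in the cited works, where $C$ is independent of $a$.

We must replace $\td(\cN)^{-1}$ by $\sqrt{\td_Y}$. For complex threefolds with trivial canonical bundle, the resulting statement is contained in \cite{OAI26}.

\begin{prop}\label{prop:large-volume}
For $a\gg0$, the function $Z_{iah}(E)=-\int_Ye^{-iah}\ch(E)\sqrt{\td_Y}$ is the central charge of a stability condition on $\Db(Y)$.
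\end{prop}

\begin{proof}
For a nonzero $E\in\sP_a(\phi)$, consider the additive function
$$
z\colon K_0(Y)_\bQ\longrightarrow\bC,\qquad z(\xi)=W_a(E\otimes\xi)/W_a(E).
$$
We claim that $z(\xi)\to\operatorname{rank}(\xi)$ for each $\xi$ as $a\to\infty$, uniformly in $E$. It suffices to treat a vector bundle $\cV$ of rank $r$.

Resolve $\cV$ on the left by sums of line bundles $\cO(j)$, and keep the terms in degrees $-d,\dots,0$. Since $\operatorname{Ext}^{d+1}$ vanishes between sheaves, $\cV$ is a direct summand of the resulting complex. Theorem~\ref{thm:Li} gives $\phi^-(E\otimes\cV)\geq\phi-o(1)$. Dualizing such a complex for $\cV^\vee$ gives $\phi^+(E\otimes\cV)\leq\phi+o(1)$. Hence $\arg z(\cV)\to0$ uniformly.

Fix $j$ such that $\cV^\vee(j)$ is globally generated. For each $m\geq1$, the bundle $\cV^\vee(j)^{\oplus m}$ is generated by $mr+d$ general sections. This yields an exact sequence of vector bundles
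$$
0\longrightarrow\cV^{\oplus m}\longrightarrow\cO(j)^{\oplus(mr+d)}\longrightarrow\cV_m\longrightarrow0.
$$
We have $\mathrm{Re}\,z(\cV_m)\geq0$ for large $a$, and $z(\cO(j))\to1$. Therefore $\mathrm{Re}\,z(\cV)\leq r+d/m+o(1)$. As $m$ is arbitrary, $\mathrm{Re}\,z(\cV)\leq r+o(1)$. The same bound for $\cV_1$ gives $\mathrm{Re}\,z(\cV)\geq r-o(1)$. The claim follows.

Choose $\xi$ with $\ch(\xi)=\td(\cN)\sqrt{\td_Y}$. It has rank one, so for large $a$ we have $|Z_{iah}-W_a|\leq\frac14|W_a|$ on semistable objects. Fix such an $a$ and a Euclidean norm on the real numerical Grothendieck group. For small $c>0$, the quadratic form
$$
Q=\tfrac14|W_a|^2-|Z_{iah}-W_a|^2-c\,\|\cdot\|^2
$$
is nonnegative on semistable objects. It is negative definite on the kernel of $W_a+t(Z_{iah}-W_a)$ for $0\leq t\leq1$. By the deformation theorem in the form of \cite{Bay19}, this segment of central charges lifts to a path of stability conditions starting at $\sigma_a$.
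\end{proof}

\section{Hyperk\"ahler varieties and their reductions}
\label{sec:reduction}

From now on, $X$ is a hyperk\"ahler variety of dimension $2n\geq4$. We first study autoequivalences over $\bC$. We then choose a specialization and describe the symmetries of its central charges.

\subsection{The extended Mukai lattice}

Put
$$
\tH=\bQ\alpha\oplus H^2(X,\bQ)\oplus\bQ\beta=N(X)_\bQ\oplus T(X)_\bQ.
$$
The following facts are due to Looijenga--Lunts, Verbitsky and Taelman \cite{LL97,Ver96,Tae23}.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item\label{L1} The group $\SO(\tH)$ acts on $H^{\rm ev}(X,\bQ)$ and preserves the Mukai pairing $\langle x,y\rangle=\int x^\vee y$. For $\lambda\in H^2$, multiplication by $e^\lambda$ is the action of the isometry
$$
B_\lambda\colon\quad\alpha\mapsto\alpha+\lambda+\tfrac12q(\lambda)\beta,\qquad
\mu\mapsto\mu+q(\lambda,\mu)\beta\quad(\mu\in H^2),\qquad\beta\mapsto\beta.
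$$
The operator acting on $H^{r,s}(X)$ by $r-s$ belongs to $\so(\tH)_\bC$ and defines the Hodge structure on $\tH$.
\item\label{L2} There is an equivariant polynomial map $\psi$, homogeneous of degree $n$, from the isotropic cone of $\tH$ to $H^{\rm ev}(X,\bQ)$, with $\psi(\alpha)=1$.
\item\label{L3} The cohomological action of any autoequivalence of $\Db(X)$ normalizes $\so(\tH)$.
\end{enumerate}
In particular, $\psi(B_\omega\alpha)=e^\omega$ and $Z_\omega(E)=-\langle\psi(B_\omega\alpha),v(E)\rangle$. The multiples of the vectors $B_\omega\alpha$ are dense in the isotropic cone. By continuity, the degree zero part of $\psi(x)$ is $(-(x,\beta))^n$, and $\psi(\beta)$ is a nonzero multiple of the point class.

\begin{lem}\label{lem:theta}
Suppose that an autoequivalence $\Phi$ takes a skyscraper sheaf $\cO_x$ to an object of nonzero rank. Then there is an autoequivalence $\Theta$ acting on $H^{\rm ev}(X,\bQ)$ through a unipotent element $\theta\in\SO(\tH)$ such that $\theta|_{T(X)}=\mathrm{id}$ and $(\theta\beta,\beta)\neq0$.
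\end{lem}

\begin{proof}
Put $P=\Phi(\cO_x)$. By Riemann--Roch, $\chi(P,P\otimes L)\neq0$ when $L$ is a high power of an ample line bundle. Set $\Theta=\Phi^{-1}\circ(L\otimes-)\circ\Phi$. By \ref{L1} and \ref{L3}, it acts by $\theta=\exp(\xi)$ for a nilpotent $\xi\in\so(\tH)$.

Fourier--Mukai transforms commute with the operator $r-s$, so $\xi$ is a Hodge endomorphism of $\tH$. Its restriction to $T(X)_\bQ$ is a nilpotent element of the field $\mathsf{E}(X)$, hence zero. Finally, the rank of $\Theta(\cO_x)$ equals $\chi(\cO_x,\Theta(\cO_x))=\chi(P,P\otimes L)\neq0$. So $\psi(\theta\beta)$ has nonzero degree zero part, which means that $(\theta\beta,\beta)\neq0$.
\end{proof}

\subsection{Autoequivalences of nonzero rank}

We check that the hypothesis of Lemma~\ref{lem:theta} holds in the two cases of Theorem~\ref{thm:main}.

\begin{lem}\label{lem:kummer}
The generalized Kummer variety $X$ of an abelian surface $A$ has an autoequivalence taking a skyscraper sheaf to an object of nonzero rank.
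\end{lem}

\begin{proof}
Let $J$ be the kernel of the sum map $A^{n+1}\to A$, with its action of $\mathfrak{S}=\mathfrak{S}_{n+1}$. The McKay correspondence \cite{BKR01,Hai01} and the equivariant Fourier--Mukai transform \cite{Plo07} give equivalences
$$
\Db(X)\cong\Db([J/\mathfrak{S}])\cong\Db([\widehat J/\mathfrak{S}]).
$$
A general $\cO_x$ corresponds to a free orbit in $J$, and then to the equivariant bundle $P$ induced from a numerically trivial line bundle on $\widehat J$. Let $L$ be a linearized ample line bundle on $\widehat J$, and let $\Phi$ be the autoequivalence of $\Db(X)$ corresponding to $L\otimes-$. The rank of $\Phi(\cO_x)$ is the equivariant Euler characteristic $\chi(P,P\otimes L)=(n+1)!\,\chi(L)$, which is nonzero.
\end{proof}

For $\mathrm{K3}^{[n]}$-type, we use Markman's hyperholomorphic bundles \cite{Mar24} in the following form, taken from \cite[Theorem~1.4 and Sections~2.2--2.3]{MSYZ}. Write $H^2(X,\bZ)=\Lambda\oplus\bZ\delta$ by parallel transport from a Hilbert scheme, where $\Lambda$ is the K3 lattice. Let $H\in\Lambda$ be primitive with $H^2=2d>0$. Let $r,m,s$ be positive integers with
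\begin{equation}\label{eq:MSYZ}
md=rs,\qquad\gcd(mr,s)=1,\qquad r\nmid d+1.
\end{equation}
These conditions say that $(mr,mH,s)$ is an isotropic Mukai vector on a general K3 surface of degree $2d$, and they ensure that its moduli space is fine and consists of vector bundles. There are then a projective variety $Y$ and an equivalence $\Db(X,\gamma_X)\cong\Db(Y,\gamma_Y)$ of twisted categories whose kernel is a twisted vector bundle. The Brauer class $\gamma_X$ is represented, up to sign, by $H/r-\delta/2$.

\begin{lem}\label{lem:K3n}
Every hyperk\"ahler variety $X$ of $\mathrm{K3}^{[n]}$-type has an autoequivalence taking a skyscraper sheaf to an object of nonzero rank.
\end{lem}

\begin{proof}
We first arrange that $\gamma_X=0$, by a variant of the argument in \cite[Section~2]{MSYZ}. Write a primitive ample class as $h=h_0+b\delta$ with $0\neq h_0\in\Lambda$. For isotropic $e\in\Lambda$, the Eichler transvection attached to $e$ and $\delta$ is a monodromy operator \cite{Mar11}, and it changes $b$ by $\pm(h_0,e)$. After changing the parallel transport, we may thus assume that $b$ is nonzero and divisible by a prime $l\geq5$.

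Write $h_0/2b=cH_1/r$ with $H_1\in\Lambda$ primitive, $r>0$ and $\gcd(c,r)=1$. Since $h$ is primitive, $l$ divides $r$. Choose $j$ prime to $2b$ with $j^2c^2H_1^2/2\not\equiv-1\pmod l$. Choose a primitive vector of $\Lambda$ congruent to $jcH_1$ modulo $r$. It can be written as $e+d_1f$, where $e,f$ is the standard basis of a hyperbolic plane in $\Lambda$.

Put $g=\gcd(r,d_1)$, and let $s>r$ be a prime congruent to $d_1/g$ modulo $r/g$. Set
$$
d=gs,\qquad m=r/g,\qquad H=e+df.
$$
Then $d\equiv d_1\pmod r$, so $l\nmid d+1$ and \eqref{eq:MSYZ} holds. Since $j$ is odd, $H/r-\delta/2$ is congruent to $jh/2b$ modulo $H^2(X,\bZ)$. Hence $\gamma_X=0$.

The resulting equivalence takes $\cO_x$ to a twisted vector bundle $P$ on $Y$. Choose a line bundle $L$ on $Y$ with $\chi(P,P\otimes L)\neq0$, and transport $L\otimes-$ to $\Db(X)$ as in Lemma~\ref{lem:kummer}.
\end{proof}

\subsection{Invisible divisor classes}

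Let $X_0$ be a specialization of $X$, and let $\ell$ be a prime invertible in $k$. After trivializing Tate twists, we identify the rings $H^*(X_0,\bQ_\ell)$ and $H^*(X,\bQ_\ell)$. The Fujiki relation $\int\lambda^{2n}=c_Xq(\lambda)^n$ shows that $q$ is rational on $\NS(X_0)$. By the Hodge index theorem, $q$ is negative definite on the orthogonal complement of $\NS(X)$ in $\NS(X_0)_\bQ$.

\begin{defn}
A class $\tau\in\NS(X_0)_\bC$ is \emph{invisible} if
\begin{equation}\label{eq:invisible}
\int_{X_0}\tau^j\cdot\spe(z)=0
\end{equation}
for every $j\geq1$ and every algebraic cycle $z$ of dimension $j$ on $X$.
\end{defn}

For such a class, and for all $\omega\in\NS(X)_\bC$ and $t\in\bC$, we have
\begin{equation}\label{eq:same-charge}
Z_{\omega+t\tau}\circ\spe=Z_\omega.
\end{equation}
Likewise $\int(\omega+t\tau)^{2n}$ is independent of $t$. By the Fujiki relation, $\tau$ is isotropic and orthogonal to $\NS(X)$.

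To find invisible classes, write $T=T(X)_\bQ$ and $\mathsf{E}=\mathsf{E}(X)$, and let $\Hg$ be the Hodge group of $T$. Decompose $T\otimes\Qlb=\bigoplus_\iota T_\iota$ according to the embeddings $\iota\colon\mathsf{E}\to\Qlb$. We use the following results, valid when $b_2(X)\geq6$.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} (Zarhin \cite{Zar83}.) If $\mathsf{E}$ is totally real, the $T_\iota$ are mutually orthogonal and $\Hg_{\Qlb}=\prod\SO(T_\iota)$. If $\mathsf{E}$ is CM, each $T_\iota$ is totally isotropic and $\Hg_{\Qlb}$ surjects onto $\mathrm{GL}(T_\iota)$.
\item\label{A2} (Andr\'e \cite{And96}.) If $X$ is defined over a finitely generated subfield of $\bC$, an open subgroup of the Galois group acts on $T\otimes\bQ_\ell(1)$ through $\Hg(\bQ_\ell)$.
\item\label{A3} (Charles \cite{Cha13}.) If $X$ is defined over a number field, its reductions at all but finitely many places satisfy the Tate conjecture for divisors.
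\item\label{A4} (Shankar--Shankar--Tang--Tayou \cite{SSTT22}, Tayou \cite{Tay22}.) If $X$ is defined over a number field, its geometric Picard number jumps at infinitely many places.
\end{enumerate}
Let us explain how \ref{A4} is read off from the references. By \cite{And96}, the Hodge structure $T$ gives an algebraic point of a GSpin Shimura variety, whose Galois representation agrees with $T\otimes\bQ_\ell(1)$ on an open subgroup. If $\dim T\geq5$, this point reduces into a special divisor at infinitely many places \cite[Theorem~4.1]{Tay22}. If $\dim T\leq4$, one applies \cite[Theorem~1.1]{Tay22}, which is \ref{A4} for K3 surfaces, to a K3 surface with rational transcendental Hodge structure $T$. In both cases, at infinitely many places a power of Frobenius fixes a nonzero vector of $T\otimes\bQ_\ell(1)$, and \ref{A3} applies.

\begin{prop}\label{prop:invisible}
Suppose that $b_2(X)\geq6$ and that $X$ is not odd arithmetic. Let $\Theta$ be an autoequivalence of $\Db(X)$. Then $X$ has a specialization that carries a nonzero invisible class, and over which $\Theta$ extends to a relative Fourier--Mukai equivalence.
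\end{prop}

\begin{proof}
Choose a finitely generated subring $A\subseteq\bC$, smooth over $\bZ[1/\ell]$, such that $X$ extends to a smooth projective family over $B=\operatorname{Spec}A$. After enlarging $A$, we may assume that $\Theta$ and all line bundles on $X$ extend. By \ref{A2}, we may also assume that $\pi_1(B)$ acts on $T\otimes\bQ_\ell(1)$ through $\Hg(\bQ_\ell)$. We speak of the \emph{odd case} if $\mathsf{E}$ is totally real and $\dim_{\mathsf{E}}T$ is odd.

\medskip
\noindent\textbf{Specialization to a number field.}
Outside the odd case, let $X_1$ be the fiber over any closed point of $B_\bQ$. In the odd case, $X$ cannot be defined over a number field. So the family is not isotrivial, and by the local Torelli theorem its period map is nonconstant. The Picard number therefore jumps at some complex point \cite{Ogu03}. The field $\mathsf{E}$ commutes with the monodromy, so by the theorem of the fixed part it acts by Hodge endomorphisms at that point too. The jump is thus at least $[\mathsf{E}:\bQ]$. Specializing further, we find a fiber $X_1$ over a closed point of $B_\bQ$ whose geometric Picard number satisfies
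$$
\rho(X_1)\geq\rho(X)+[\mathsf{E}:\bQ].
$$

\medskip
\noindent\textbf{Reduction modulo $p$.}
Apply \ref{A3} and \ref{A4} to $X_1$. We obtain a point $b\in B(\overline{\bF}_p)$ whose fiber $X_0$ satisfies the Tate conjecture for divisors and has $\rho(X_0)>\rho(X_1)$. Choose \'etale coordinates on $B$ near $b$, and lift their values at $b$ to algebraically independent elements of the Witt ring $R=W(\overline{\bF}_p)$. Hensel's lemma gives an injective homomorphism $A\to R$ lifting $b$, and this extends to an isomorphism $\bC\cong\overline K$. Thus $X_0$ is a specialization of $X$ over which $\Theta$ extends.

\medskip
\noindent\textbf{An isotropic Tate class.}
Let $\varphi\in\Hg(\bQ_\ell)$ be a power of the Frobenius at $b$ that has no nontrivial root of unity as an eigenvalue. Let $S_\iota\subseteq T_\iota$ be its fixed space. By the Tate conjecture, $\bigoplus S_\iota$ is the orthogonal complement of $\NS(X)$ in $\NS(X_0)\otimes\Qlb$. In particular it is nonzero and nondegenerate. We claim that some $S_\iota$ contains a nonzero isotropic vector $x$.
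\begin{itemize}
\item If $\mathsf{E}$ is CM, this follows from \ref{A1}.
\item Suppose that $\mathsf{E}$ is totally real and $\dim_{\mathsf{E}}T$ is even. Each $S_\iota$ is nondegenerate, and $\varphi$ has no eigenvalue $\pm1$ on its orthogonal complement in $T_\iota$. That complement has even dimension, and hence so does $S_\iota$. Thus some $S_\iota$ has dimension at least two.
\item In the odd case, $\sum\dim S_\iota>[\mathsf{E}:\bQ]$, so again some $S_\iota$ has dimension at least two.
\end{itemize}
A quadratic space of dimension at least two over $\Qlb$ has a nonzero isotropic vector, which proves the claim.

By \ref{A1}, some element of $\Hg(\Qlb)$ sends $x$ to $2x$. For a cycle $z$ of dimension $j\geq1$ on $X$, the polynomial $y\mapsto\int y^jz$ on $T$ is a Hodge tensor, so it is invariant under $\Hg$. Being homogeneous of degree $j$, it vanishes at $x$. Now \eqref{eq:invisible} is a system of polynomial equations with rational coefficients on $\NS(X_0)_\bQ$, and it has the nonzero solution $x$ over $\Qlb$. By the Nullstellensatz, it has a nonzero solution over $\overline\bQ\subseteq\bC$.
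\end{proof}

\begin{rmk}
This is the only place where odd arithmetic varieties are excluded. For such a variety the proof still works as soon as there is one place, outside the finite set discarded above, at which the Picard number jumps by more than $[\mathsf{E}:\bQ]$. We do not know whether such a place always exists.
\end{rmk}

\subsection{An arithmetic group of symmetries}
\label{subsec:group}

Let $\Theta$ be as in Lemma~\ref{lem:theta}, and let $X_0$ and $\tau$ be as in Proposition~\ref{prop:invisible}. Let $S\subseteq\NS(X_0)_\bQ$ be the smallest subspace with $\tau\in S_\bC$. It is orthogonal to $\NS(X)$, negative definite, and of dimension at least two. Put
$$
N=N(X)_\bQ,\qquad V=N\oplus S,\qquad G=\SO(V_\bR)^\circ.
$$
The space $V$ has signature $(2,m)$ with $m\geq3$, so $G$ is simple of real rank two. Let $\cD$ be the component of the period domain of $V$ that contains $\cK(X)$.

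We regard $V\otimes\bQ_\ell$ as a subspace of $\tH\otimes\bQ_\ell$. For $E\in\Db(X_0)$, the formula
$$
f_E(\Omega)=-\langle\psi(\Omega),v(E)\rangle
$$
defines a homogeneous function of degree $n$ on the isotropic cone of $V\otimes\bQ_\ell$. For $\lambda\in\NS(X)_\bQ\oplus S$, its value at $B_\lambda\alpha$ is the rational intersection number $Z_\lambda(E)$. Hence $f_E$ is defined over $\bQ$ and depends only on the numerical class of $E$. In particular, it can be evaluated at complex points. Let $\cU\subseteq\cD$ be the set of points $[\Omega]$ for which $E\mapsto f_E(\Omega)$ is the central charge of a stability condition on $\Db(X_0)$.

\begin{prop}\label{prop:open-set}
The set $\cU$ is open, nonempty, and invariant under an arithmetic subgroup $\Gamma\subseteq G$.
\end{prop}

\begin{proof}
Openness is Bridgeland's deformation theorem. Nonemptiness is Proposition~\ref{prop:large-volume}, applied to a projective embedding of $X_0$ that extends to $\cX$.

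Let $\Gamma$ be generated by $\theta$ and by the $B_\lambda$, where $\lambda$ runs through the classes of line bundles on $X_0$ lying in $\NS(X)_\bQ\oplus S$. These unipotent isometries preserve $V$; for $\theta$, this is because it is the identity on $T(X)\otimes\bQ_\ell\supseteq S$. Each $\gamma\in\Gamma$ comes from an autoequivalence $\Phi_\gamma$ of $\Db(X_0)$, and \ref{L1} and \ref{L2} give
$$
f_{\Phi_\gamma(E)}(\gamma\Omega)=f_E(\Omega).
$$
So $\Gamma$ preserves $\cU$.

The $B_\lambda$ form a lattice in the unipotent radical of the stabilizer of $\bR\beta$. Since $(\theta\beta,\beta)\neq0$, conjugation by $\theta$ takes this radical to an opposite one. Hence $\Gamma$ is Zariski dense in $\SO(V)$.

The functions of degree $n$ on the isotropic cone form an irreducible representation of $\SO(V)$ with finite kernel. In it, the $f_E$ form a nonzero, finitely generated, $\Gamma$-invariant group of rational vectors. By Zariski density, this group is a lattice. So $\Gamma$ is contained in an arithmetic group, and in particular it is discrete.

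By a theorem of Benoist and Miquel \cite{BM20}, which extends work of Oh, a discrete Zariski dense subgroup of a simple real algebraic group of real rank at least two is a lattice as soon as it contains a lattice in the unipotent radical of a proper parabolic subgroup. Thus $\Gamma$ has finite index in the arithmetic group containing it.
\end{proof}

\section{Discs in period domains}
\label{sec:discs}

We keep the notation $N,S,V,G,\cD,\Gamma,\cU$ of Section~\ref{subsec:group}. Put $G_1=\SO(N_\bR)^\circ$, $\Gamma_1=\Gamma\cap G_1$, and $\cD_1=\cK(X)\subseteq\cD$. Each $[\Omega]\in\cD_1$ is the center of a disc
$$
\bD_\Omega=\bigl\{[\Omega+t\tau]\;\big|\;|t|^2\,|(\tau,\overline\tau)|<(\Omega,\overline\Omega)\bigr\}\subseteq\cD.
$$
Our aim is to control the set
$$
\cB=\{[\Omega]\in\cD_1\mid\bD_\Omega\cap\cU=\varnothing\}.
$$

\subsection{Invariant vectors of bounded length}

The plane $\bC\Omega\oplus\bC\tau$ is totally isotropic, and the Hermitian form $(x,\overline y)$ has signature $(1,1)$ on it. Let $H_\Omega\cong\mathrm{SU}(1,1)$ be its special unitary group. We embed $H_\Omega$ in $G$ by letting it act on the conjugate plane by the conjugate representation, and trivially on the orthogonal complement of both planes. Then
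$$
H_\Omega\cdot[\Omega]=\bD_\Omega,\qquad H_{g\Omega}=gH_\Omega g^{-1}\quad\text{for }g\in G_1.
$$

Let $\|\cdot\|_\Omega$ be the Euclidean norm on $V_\bR$ obtained by reversing the sign of the quadratic form on $\{\Omega,\overline\Omega\}^\perp$. It induces a norm on the real points of
$$
\bW={\textstyle\bigwedge^\bullet}V\oplus{\textstyle\bigwedge^\bullet}\so(V),
$$
and $\|gw\|_{g\Omega}=\|w\|_\Omega$. Fix a $\Gamma$-invariant lattice $V_\bZ\subseteq V$, and let $\bW_\bZ\subseteq\bW$ be the induced lattice.

Fix also a base point $[\Omega_0]\in\cD_1$. Write $H=H_{\Omega_0}$ and $\|\cdot\|=\|\cdot\|_{\Omega_0}$, and let $U\subseteq H$ be a nontrivial unipotent one-parameter subgroup. We need three theorems on the space $G/\Gamma$.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} (Nondivergence, after Dani and Margulis; see \cite[Section~5]{KM98}.) There is a compact set $C\subseteq G/\Gamma$ with the following property. If $Ug\Gamma$ misses $C$, then there is a nonzero decomposable $w\in\bigwedge^jV_\bZ$, with $0<j<\dim V$, such that $gw$ is fixed by $U$ and $\|gw\|<1$.
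\item\label{D2} (Ratner \cite{Rat91}.) The closure of an $H$-orbit is the support of an $H$-invariant ergodic probability measure. This measure is $U$-ergodic by Mautner's lemma.
\item\label{D3} (Mozes--Shah \cite{MS95}; see \cite{Sha91} for the rationality of $L$.) Let $\mu_m$ be $U$-invariant ergodic probability measures whose supports meet a fixed compact set. After passing to a subsequence, they converge to the homogeneous probability measure on a closed set $gL\Gamma/\Gamma$, where $L$ is the identity component of the group of real points of a $\bQ$-subgroup. Moreover, there are $\varepsilon_m\to1$ in $G$ with $\operatorname{supp}\mu_m\subseteq\varepsilon_mgL\Gamma/\Gamma$ for large $m$.
\end{enumerate}

\begin{lem}\label{lem:bounded}
There is a constant $c$ such that, for each $[\Omega]\in\cB$, some $w\in\bW_\bZ$ with $\|w\|_\Omega\leq c$ is fixed by $H_\Omega$ but not by $G$.
\end{lem}

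\begin{proof}
Otherwise there are points $[\Omega_m]=g_m[\Omega_0]\in\cB$, with $g_m\in G_1$, for which no such vector has length at most $m$. The orbits $Hg_m^{-1}\Gamma$ miss the nonempty open set
$$
\cU'=\{g\Gamma\in G/\Gamma\mid g^{-1}[\Omega_0]\in\cU\}.
$$

Suppose that $Hg_m^{-1}\Gamma$ misses $C$. Apply \ref{D1} to $hg_m^{-1}$, where $h$ runs through the circle in $H$ that fixes $[\Omega_0]$. This circle preserves $\|\cdot\|$, and it gives infinitely many distinct groups $h^{-1}Uh$. Only finitely many lattice vectors $w$ satisfy $\|g_m^{-1}w\|<1$. So for one of the vectors $w$ supplied by \ref{D1}, the vector $g_m^{-1}w$ is fixed by two distinct conjugates of $U$, and hence by $H$. Then $w$ is fixed by $H_{\Omega_m}$ and $\|w\|_{\Omega_m}<1$. It is not fixed by $G$, since $V_\bR$ is irreducible. This contradicts the choice of $\Omega_m$.

Thus all the orbits meet $C$. Apply \ref{D3} to the measures that \ref{D2} attaches to their closures. The limit measure vanishes on $\cU'$, so $L\neq G$. For large $m$, the set $Hg_m^{-1}$ is covered by the countably many closed analytic submanifolds $\varepsilon_mgL\gamma$ with $\gamma\in\Gamma$. As $H$ is connected, Baire's theorem gives a single $\gamma_m\in\Gamma$ with
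$$
Hg_m^{-1}\subseteq\varepsilon_mgL\gamma_m.
$$
In particular, $L$ is nontrivial.

Let $w\in\bW_\bZ$ span the top exterior power of the Lie algebra of $L$. The group $L$ contains a lattice, so it is unimodular and fixes $w$. The group $G$ does not fix $w$, because its Lie algebra is simple. Put $w_m=\gamma_m^{-1}w$. Then
$$
hg_m^{-1}w_m=\varepsilon_mgw\qquad\text{for all }h\in H.
$$
So $w_m$ is fixed by $H_{\Omega_m}$, and $\|w_m\|_{\Omega_m}=\|\varepsilon_mgw\|$ is bounded. This is again a contradiction.
\end{proof}

\subsection{Algebraicity of the exceptional set}
\label{subsec:weakly-special}

For $[\Omega]\in\cD_1$ and $|z|=1$, let $r_\Omega(z)\in G_1$ be the rotation that multiplies $\Omega$ by $z$ and is trivial on $\{\Omega,\overline\Omega\}^\perp$. A \emph{weakly special subdomain} of $\cD_1$ is an orbit $F(\bR)^\circ\cdot[\Omega]$, where $F\subseteq\SO(N)$ is a reductive $\bQ$-subgroup normalized by all $r_\Omega(z)$. Its image in an arithmetic quotient of $\cD_1$ is a closed algebraic subvariety of the same dimension, called a \emph{weakly special subvariety} \cite{Moo98,UY11}. Points and Heegner divisors are examples.

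For $w\in\bW$, put
$$
\cD_w=\{[\Omega]\in\cD_1\mid H_\Omega\text{ fixes }w\}.
$$

\begin{lem}\label{lem:Dw}
Suppose that $w\in\bW$ is not fixed by $G$ and that $\cD_w\neq\varnothing$. Then the $\SO(N_\bC)$-orbit of $w$ is closed, and $\cD_w$ is a proper weakly special subdomain of $\cD_1$.
\end{lem}

\begin{proof}
Let $\kappa(z)\in\SO(S_\bR)$ be the rotation that multiplies $\tau$ by $z$ and is trivial on $\{\tau,\overline\tau\}^\perp$. It commutes with $G_1$ and preserves $\|\cdot\|_{\Omega'}$ for every $[\Omega']\in\cD_1$. Let $[\Omega]\in\cD_w$. Since $r_\Omega(z)\kappa(z)^{-1}\in H_\Omega$, we have
\begin{equation}\label{eq:circle}
r_\Omega(z)w=\kappa(z)w.
\end{equation}
Hence the function $[\Omega']\mapsto\|w\|^2_{\Omega'}$ on $\cD_1$ is invariant under $r_\Omega(-1)$, the geodesic symmetry at $[\Omega]$. So $[\Omega]$ is a critical point of this function.

Criticality says that $\xi w$ is orthogonal to $w$ for every $\xi\in\so(N_\bR)$ that is self-adjoint for $\|\cdot\|_\Omega$. The same holds trivially for skew-adjoint $\xi$. By the Kempf--Ness theorem \cite{KN79}, the complex orbit of $w$ is closed and the stabilizer $F\subseteq\SO(N)$ of $w$ is reductive. The group $F$ is defined over $\bQ$, and by \eqref{eq:circle} it is normalized by $r_\Omega(z)$.

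Along a geodesic $\exp(s\xi)[\Omega]$, with $\xi$ self-adjoint, our function is a positive combination of exponentials in $s$. It is strictly convex unless $\xi w=0$. Every point of $\cD_w$ is critical, so it has the form $\exp(\xi)[\Omega]$ with $\xi w=0$. Conversely, $F(\bR)^\circ$ preserves $\cD_w$. Therefore $\cD_w=F(\bR)^\circ\cdot[\Omega]$.

Finally, suppose that $\cD_w=\cD_1$. Identify $\so(V)$ with $\bigwedge^2V$. The complexified Lie algebra of $H_\Omega$ contains $\Omega\wedge\overline\tau$, and the vectors $\Omega$ span $N_\bC$. So $N_\bC\wedge\overline\tau$ annihilates $w$. The vectors $y\in S_\bC$ for which $N_\bC\wedge y$ annihilates $w$ form a subspace defined over $\bQ$. By the minimality of $S$, this subspace is $S_\bC$. But $N\wedge S$ generates the Lie algebra $\so(V)$, so $G$ fixes $w$, contrary to the hypothesis.
\end{proof}

\begin{prop}\label{prop:exceptional}
The set $\cB$ is contained in the union of finitely many $\Gamma_1$-orbits of proper weakly special subdomains of $\cD_1$.
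\end{prop}

\begin{proof}
Let $\Sigma$ be the set of $w\in\bW_\bZ$ that are not fixed by $G$ and satisfy $\|w\|_\Omega\leq c$ for some $[\Omega]\in\cD_w$. By Lemma~\ref{lem:bounded}, the sets $\cD_w$ with $w\in\Sigma$ cover $\cB$. In view of Lemma~\ref{lem:Dw}, it is enough to show that $\Sigma$ is finite modulo $\Gamma_1$.

Choose finitely many generators of the ring of $\SO(N)$-invariant polynomials on $\bW$ that take integer values on $\bW_\bZ$. Each element of $\Sigma$ is a $G_1$-translate of a vector in a fixed ball, so these generators take finitely many values on $\Sigma$. Invariants separate closed orbits. Hence $\Sigma$ lies in finitely many closed $\SO(N_\bC)$-orbits. By the theorem of Borel and Harish-Chandra \cite[Theorem~6.9]{BHC62}, the lattice points of a closed orbit form finitely many orbits under the arithmetic group $\Gamma_1$.
\end{proof}

\subsection{Realization of K\"ahler classes}

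We can now assemble the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose $\Theta$ by Lemma~\ref{lem:theta}, and choose $X_0$ and $\tau$ by Proposition~\ref{prop:invisible}. The groups $\Gamma_1$ and $\mathrm{O}^+(N(X))$ are commensurable. By Proposition~\ref{prop:exceptional}, the image of $\cB$ in $\cM(X)$ therefore lies in a finite union $\Delta$ of proper weakly special subvarieties.

Let $\omega\in\cK(X)$ have image outside $\Delta$, and put $\Omega=B_\omega\alpha$. Then $[\Omega+t\tau]\in\cU$ for some $t$. As $\tau$ is isotropic and orthogonal to $\omega$, we have $\Omega+t\tau=B_{\omega+t\tau}\alpha$. So $Z_{\omega+t\tau}$ is the central charge of a stability condition on $\Db(X_0)$. By \eqref{eq:same-charge}, its composition with $\spe$ is $Z_\omega$, which is numerical. Proposition~\ref{prop:lift} shows that $\omega$ is realized.
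\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second Betti number of $X$ is $7$ or $23$. Lemmas~\ref{lem:kummer} and~\ref{lem:K3n} supply the autoequivalence required in Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mirror}]
The period map $B\to\cM(X)$ is algebraic by Borel's theorem \cite{Bor72}. It is dominant by local completeness and the local Torelli theorem. The preimage of $\cM(X)\setminus\Delta$ is the required open subset.
\end{proof}

\end{document}
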